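# Universality for random convolution operators on finite groups, and the circular law for sums of independent matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic eigenvalue distribution of a random convolution operator on an arbitrary large finite group. The coefficients are i.i.d. with mean zero and finite variance, and nothing else is assumed. The distribution is universal, and it is the circular law exactly when the commuting probability of the group tends to zero. The proof rests on a circular law, with a least singular value bound, for general sums of independent matrices that have isotropic covariance and summands of Hilbert–Schmidt norm at most $n^{-\varepsilon}$. We also obtain the circular law for random Cayley digraphs, and for matrices with i.i.d. coordinates in any orthonormal basis of $\mathbb R^{n\times n}$.

## 1. Introduction

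Throughout, $\xi$ is a fixed complex random variable with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$, and $\xi_g,\xi_i$ are independent copies of it. For a finite group $G$, the random $G$-circulant matrix is
$$M_G=|G|^{-1/2}\,[\xi_{gh^{-1}}]_{g,h\in G}.$$
We write $\mu_X$ for the empirical eigenvalue distribution of a matrix $X$, $\mu_\circ$ for the uniform law on the unit disc, and $d_{BL}$ for the bounded Lipschitz distance. The operator and Hilbert–Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$.

### Previous results

Meckes [Me] found the limit of $\mu_{M_G}$ for abelian groups and raised the nonabelian case. Adamczak [Ad] found the limiting *singular value* distribution for general groups when $\mathbb E\xi^2=0$. He obtained the *eigenvalue* distribution only for standard complex Gaussian $\xi$. Zhao [Zh] extended both results to general $\mathbb E\xi^2$, again with Gaussian coefficients for the eigenvalues. To my knowledge, the non-Gaussian eigenvalue problem has remained open, even for random signs on the symmetric group.

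The difficulty lies in the irreducible representations $\rho$ of large dimension $d_\rho$. The matrix $M_G$ is unitarily equivalent to a direct sum of $d_\rho$ copies of each block
$$Y_\rho=|G|^{-1/2}\sum_{g}\xi_g\,\rho(g).$$
These blocks are not normal, so one needs a lower bound on the least singular value of $Y_\rho-z$.

The proof of the circular law by Tao and Vu [TV] uses independent rows, whereas here each $\xi_g$ multiplies a matrix of full rank. General results for dependent entries, such as [AC, AK, Ha], require a density as well as structural assumptions. The universality principle of Brailovskaya and van Handel [BvH] covers sums of independent matrices, but it does not bound the least singular value inside the spectrum.

### New results

For an irreducible representation $\rho$ of dimension $d$, let $\Omega$ be $0$, the identity, or the standard symplectic matrix, according as $\rho$ has complex, real or quaternionic type. Let $\theta_\rho=\mathbb E\mu_\Gamma$, where $\Gamma$ is the centered Gaussian $d\times d$ matrix with
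$$\mathbb E\,\Gamma_{ab}\overline{\Gamma_{ce}}=\frac{\delta_{ac}\delta_{be}}d,\qquad \mathbb E\,\Gamma_{ab}\Gamma_{ce}=\mathbb E\xi^2\,\frac{\Omega_{ac}\Omega_{be}}d. \tag{1.1}$$
For real $\xi$ these are the complex, real and quaternionic Ginibre ensembles. Let $\operatorname{cp}(G)$ be the probability that two independent uniform elements of $G$ commute.

**Theorem 1.1.** *Along any sequence of finite groups with $|G|\to\infty$,*
$$\mathbb E\,d_{BL}\Big(\mu_{M_G},\ \sum_{\rho\in\widehat G}\frac{d_\rho^2}{|G|}\,\theta_\rho\Big)\to0 .$$
*Moreover, $\mu_{M_G}\to\mu_\circ$ in probability if and only if $\operatorname{cp}(G)\to0$.*

For example, the circular law holds for symmetric groups and for nonabelian finite simple groups.

**Theorem 1.2.** *Fix $\varepsilon>0$ and suppose $\operatorname{cp}(G)\to0$. Let $\Sigma\subset G$ contain each element independently with probability $q\le1/2$, where $q|G|\ge|G|^{1/2+\varepsilon}$. Then the eigenvalue distribution of the adjacency matrix of the Cayley digraph of $(G,\Sigma)$, divided by $\sqrt{q(1-q)|G|}$, converges in probability to $\mu_\circ$.*

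Both theorems follow from results that do not involve groups. Call a centered random matrix $U\in M_n(\mathbb C)$ **$K$-isotropic** if
$$\mathbb E\,U_{ab}\overline{U_{ce}}=\frac{\delta_{ac}\delta_{be}}n,\qquad \|\mathbb E[UXU]\|_2\le\frac Kn\|X\|_2\quad\text{for all }X\in M_n(\mathbb C). \tag{1.2}$$
For real $U$ the first condition implies the second, since then $\mathbb E[UXU]=X^{\mathsf T}/n$. For complex $U$ some second condition is needed to exclude the GUE.

**Theorem 1.3.** *Fix $K\ge1$ and $0<\varepsilon\le1/2$. Let $Y=\sum_iZ_i$ be a finite sum of independent centered $n\times n$ matrices with $\|Z_i\|_2\le n^{-\varepsilon}$, and suppose $Y$ is $K$-isotropic. Then $\mathbb E\,d_{BL}(\mu_Y,\mu_\circ)\to0$ as $n\to\infty$, uniformly over such $Y$. For fixed $|z|<1$ and all $x\ge0$,*
$$\mathbb P\big(s_{\min}(Y-z)\le x/n\big)\le n^{o(1)}\big(x+n^{-\varepsilon/2}\big).$$

The circular law fails for $\varepsilon=0$. Indeed, if the entries are independent, equal to $\pm1$ with probability $1/(2n)$ each and to $0$ otherwise, then a positive fraction of the rows vanish.

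**Theorem 1.4.** *Fix $K\ge 1$. Let $(T_i)$ be a finite family of deterministic $n\times n$ matrices with*
$$\sum_i(T_i)_{ab}\overline{(T_i)_{ce}}=\frac{\delta_{ac}\delta_{be}}n,\qquad\Big\|\sum_iT_iXT_i\Big\|_2\le\frac Kn\|X\|_2\quad\text{for all }X. \tag{1.3}$$
*Then $\mathbb E\,d_{BL}(\mu_{\sum\xi_iT_i},\mu_\circ)\to0$ as $n\to\infty$, uniformly over such families.*

Condition (1.3) holds whenever $(\sqrt n\,T_i)$ is an orthonormal basis of $\mathbb R^{n\times n}$. The basis of matrix units gives the Tao–Vu theorem, with convergence in probability. The condition also holds for $T_g=|G|^{-1/2}\rho(g)$, so every individual block $Y_\rho$ of large dimension obeys the circular law.

### Method

We first show that each summand $Z_i$ moves the small singular values by much less than their spacing $1/n$. This follows from a two-resolvent bound in Hilbert–Schmidt norm, of the kind proved for Wigner matrices in [CES, CEH]. We use the method of characteristics [HL, SW, CEH] and an induction on scales as in [KY]. The flow is run directly on the non-Gaussian matrix $A+\sqrt t\,Y$, using an approximate integration by parts in the spirit of Stein's method and [BvH].

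This bound shows that integration by parts remains accurate *below* the scale $1/n$. Applied there to a regularized log-determinant, it yields the least singular value estimate. No Littlewood–Offord theory is used.

## 2. Setting and tools

Write $\operatorname{tr}=n^{-1}\operatorname{Tr}$. For $X\in M_n(\mathbb C)$ put
$$\hat X=\begin{pmatrix}0&X\\0&0\end{pmatrix},\qquad\mathbf X=\hat X+\hat X^*.$$
Fix $\varepsilon\in(0,1/2]$, $\kappa\in(0,1]$ and $K\ge1$. In Sections 2–4 we assume the following.

* **(H1)** $Y=\sum_iZ_i$ is a finite sum of independent centered matrices with $\|Z_i\|_2\le n^{-\varepsilon}$.
* **(H2)** There is a centered matrix $V$, independent of $Y$, such that $U=Y+V$ is $K$-isotropic and $\|\mathbb E\mathbf V^2\|\le n^{-1/2-\varepsilon}$.
* **(H3)** $A$ is deterministic, $\operatorname{tr}AA^*\le K$, and $\operatorname{tr}(AA^*+\kappa^2)^{-1}\ge1$.

The matrix $V$ will account for truncation. These assumptions give
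$$\sum_i\mathbb E\|Z_i\|_2^2\le n,\qquad\mathbb E\|V\|_2^2\le n^{1/2-\varepsilon}.$$
Set $W_t=A+\sqrt t\,Y$ for $0\le t\le1$.

Constants may depend on $\varepsilon,\kappa,K$ and on quantities declared fixed. All estimates are uniform in everything else, including the number of summands, and $n$ is large.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-D})$ for every fixed $D$. We write $X\prec y$ if $|X|\le n^cy$ w.o.p. for every fixed $c>0$. If in addition $|X|\le n^Cy$ deterministically, then $\|X\|_{L^p}\le n^{o(1)}y$ for each fixed $p$. We may therefore take expectations of such bounds. By the Minkowski and Markov inequalities, we may also integrate them over a parameter. Below, the deterministic bounds always follow from the trivial bound on the resolvent.

### Resolvents

For real $\eta\ne0$ let $S=(WW^*+\eta^2)^{-1}$, $\tilde S=(W^*W+\eta^2)^{-1}$, and
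$$R=R(W,\eta)=(\mathbf W-\mathrm i\eta)^{-1}=\begin{pmatrix}\mathrm i\eta S&SW\\W^*S&\mathrm i\eta\tilde S\end{pmatrix}.$$
For positive spectral parameters and $B\in M_n(\mathbb C)$ define
$$m(\eta)=\eta\operatorname{tr}S,\qquad\psi_B(\eta)=\operatorname{Tr}(R\hat B)=\operatorname{Tr}(BW^*S),$$
$$\Phi_B(\eta_1,\eta_2)=-\operatorname{Tr}\big(R(\eta_1)\hat BR(\eta_2)\hat B^*\big)=\operatorname{Tr}\big(\operatorname{Im}R(\eta_1)\,\hat B\operatorname{Im}R(\eta_2)\,\hat B^*\big).$$
A prime on these functions denotes $\partial_\eta$. The spectral theorem gives $|m'|\le m/\eta$ and $|m''|\le2m/\eta^2$.

We measure perturbations with the weight
$$Q=Q(W,\eta)=\big((\mathbf W^2+\eta^2)^{-1/2}+n^{-2}\big)^{1/2},\qquad n^{-2}\le\eta\le n^2.$$
It is block diagonal, and $\|Q\|^2\le2/\eta$. The corresponding scalar inequalities give
$$Q^2\le2n^{-2}+3\sum_{j\ge0:\ 2^j\eta\le n^2}\operatorname{Im}R(2^j\eta), \tag{2.1}$$
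$$\operatorname{Im}R(\eta)\le\frac{\tilde\eta}{\eta}\operatorname{Im}R(\tilde\eta),\qquad Q(\eta)^2\le\frac{\tilde\eta}\eta\,Q(\tilde\eta)^2\qquad(\eta\le\tilde\eta). \tag{2.2}$$
If $\tilde Q\ge0$ and $\tilde Q^2\le aQ^2$, then $\|\tilde QE\tilde Q\|\le a\|QEQ\|$ for every $E$, and likewise for $\|\cdot\|_2$.

**Lemma 2.1.** *Let $Q=Q(W,\eta)$ and let $\zeta$ be real with $|\zeta|\ge\eta$.*

1. *$R(W,\zeta)=QNQ$ with $\|N\|\le1$. If $E\in M_{2n}(\mathbb C)$ and $\|QEQ\|\le1/2$, then $(\mathbf W+E-\mathrm i\zeta)^{-1}=Q\tilde NQ$ with $\|\tilde N\|\le2$.*
2. *If $\|Q\mathbf PQ\|\le(\log n)^{-2}$, then each of $Q^2$ and $Q(W+P,\eta)^2$ is at most $C\log n$ times the other.*

*Proof.* Part 1 follows from the spectral theorem and a Neumann series. It gives $\operatorname{Im}R(W+P,2^j\eta)\le2Q^2$, so $Q(W+P,\eta)^2\le C(\log n)Q^2$ by (2.1). Hence $\|Q(W+P,\eta)\mathbf PQ(W+P,\eta)\|\le1/2$, and the same argument applies with $W$ and $W+P$ exchanged. ∎

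### Approximate integration by parts

Let $\nabla_X$ be the real directional derivative in $W$ in the direction $X$. For a random matrix $X$, the symbol $\mathbb E_X$ means that we insert an independent copy of $X$ and average over it, keeping $W$ fixed. Put $\mathcal L_X=\frac12\mathbb E_X\nabla_X^2$. Then
$$\mathcal L_Y=\sum_i\mathcal L_{Z_i}=\mathcal L_U-\mathcal L_V.$$

Given $W=W_t$, let $Z_i'$ be an independent copy of $Z_i$ and set
$$W^i=W-\sqrt tZ_i,\qquad W'=W^i+\sqrt tZ_i',\qquad\mathcal P_i=\{aZ_i+bZ_i':a,b\in[-1,1]\}.$$
The pairs $(W,Z_i')$ and $(W',Z_i)$ have the same law.

**Lemma 2.2.** *For smooth real $h$ and $0<t\le1$,*
$$\Big|\frac d{dt}\mathbb Eh(W_t)-\mathbb E\mathcal L_Yh(W_t)\Big|\le\sum_i\mathbb E\mathcal R_i(h),\qquad\mathcal R_i(h)=\sup_{X,P\in\mathcal P_i}\big|\nabla_X\nabla_{Z_i'}^2h(W^i+P)\big|.$$

*Proof.* The derivative equals
$$\frac1{2\sqrt t}\sum_i\mathbb E\nabla_{Z_i}h(W)=\frac1{2\sqrt t}\sum_i\mathbb E\nabla_{Z_i'}h(W^i+\sqrt tZ_i').$$
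Expand around $W^i$. The constant term has mean zero. So the $i$th term is $\frac12\mathbb E\nabla^2_{Z_i'}h(W^i)$, up to an error of at most $\frac14\mathbb E\mathcal R_i(h)$. Replacing $W^i$ by $W$ costs at most $\frac12\mathbb E\mathcal R_i(h)$. ∎

**Lemma 2.3.** *Let $W=W_t$ and $Q(\cdot)=Q(\cdot,\eta)$. Suppose $\|Q(W)\mathbf BQ(W)\|_2\prec n^{\varepsilon/2}\|B\|_2$ for deterministic $B$. Then for each $i$, w.o.p., $Q(W^i)^2\le C(\log n)\,Q(W)^2$.*

*Proof.* Since $Z_i'$ is independent of $W$, we have $\|Q(W)\mathbf Z_i'Q(W)\|\le n^{-\varepsilon/4}$ w.o.p. By symmetry, $\|Q(W')\mathbf Z_iQ(W')\|\le n^{-\varepsilon/4}$ w.o.p.

Now $W+\sqrt tZ_i'=W'+\sqrt tZ_i$. Two applications of Lemma 2.1(2) give $Q(W)^2\le C(\log n)^2Q(W')^2$. Thus $\|Q(W)\mathbf Z_iQ(W)\|\le(\log n)^{-2}$, and a third application finishes the proof. ∎

Under the hypothesis of Lemma 2.3, every bound $\|Q(W)EQ(W)\|_2\prec y$ with deterministic $E$ transfers to $Q(W^i)$. Since $W^i$ is independent of $(Z_i,Z_i')$, the transferred bounds hold *conditionally on* $(Z_i,Z_i')$, and we may take $E=\mathbf Z_i$ or $E=\mathbf Z_i'$ in them. This avoids any union bound over $i$.

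### Exact identities

Let $\Delta=\frac1n\sum_{a,b}\partial_{W_{ab}}\partial_{\overline{W_{ab}}}$. For a $2\times2$ block matrix $E$, put $\mathcal S[E]=\operatorname{diag}\big((\operatorname{tr}E_{22})I,(\operatorname{tr}E_{11})I\big)$. Differentiating the resolvent gives
$$\Delta R=R\,\mathcal S[R]\,R=\mathrm imR^2=m\,\partial_\eta R.$$
Therefore
$$\Delta m=mm',\qquad\Delta\psi_B'=m'\psi_B'+m\psi_B''. \tag{2.3}$$
Write $R_j=R(\eta_j)$ and $\Theta=\operatorname{Tr}\big(BW^*S(\eta_1)S(\eta_2)\big)$. Then
$$\Delta\Phi_B=\sum_{j=1}^2m(\eta_j)\,\partial_{\eta_j}\Phi_B+\frac2n\eta_1\eta_2|\Theta|^2. \tag{2.4}$$
To see this, note that the cross term is $-\operatorname{Tr}\big(\mathcal S[R_1\hat BR_2]\,R_2\hat B^*R_1\big)$. The diagonal blocks of $R_1\hat BR_2$ have traces $\mathrm i\eta_1\Theta$ and $\mathrm i\eta_2\Theta$. Those of $R_2\hat B^*R_1$ have traces $\mathrm i\eta_1\overline\Theta$ and $\mathrm i\eta_2\overline\Theta$.

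Finally, the resolvent identity for $S$ gives
$$\Theta=-\frac1{\eta_1+\eta_2}\int_0^1\psi_B'\big(\eta_1+u(\eta_2-\eta_1)\big)\,du. \tag{2.5}$$

## 3. The local law

### Characteristics

Let $r(\omega)=\operatorname{tr}(AA^*+\omega^2)^{-1}$ and $m_0(\omega)=\omega r(\omega)$. By (H3) there is a unique $\omega_*\in[\kappa,1]$ with $r(\omega_*)=1$. For $\omega\ge\omega_*$ we have $m_0\le\min(\omega,1/\omega)\le1$ and $|m_0'|\le r\le1$. Put
$$\eta_t(\omega)=\omega-tm_0(\omega),\qquad J_t=\partial_\omega\eta_t=1-tm_0'(\omega).$$
By Cauchy–Schwarz, $m_0'\le r-2\kappa^2r^2$. Considering $tr\le1/2$ and $tr>1/2$ separately, we get $\kappa^2/2\le J_t\le2$.

Thus $\eta_t$ is an increasing bijection from $[\omega_*,\infty)$ onto $[(1-t)\omega_*,\infty)$. Define $\mathfrak m_t$ by $\mathfrak m_t(\eta_t(\omega))=m_0(\omega)$. Then
$$\mathfrak m_t\le\min(1,1/\eta),\qquad\mathfrak m_t'=m_0'/J_t,\qquad|\mathfrak m_t'|\le2\kappa^{-2},\qquad|\mathfrak m_t''|=|m_0''|/J_t^3\le C/\eta^2.$$
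Let
$$\mathcal D(\ell)=\{(t,\eta):0\le t\le1,\ \eta\ge\max(\ell,(1-t)\omega_*)\}.$$
Each point of $\mathcal D(\ell)$ is the endpoint of a unique *characteristic* $\eta_s=\eta_s(\omega)$, $0\le s\le t$. It decreases in $s$ and stays in $\mathcal D(\ell)$. Distinct characteristics do not cross. If $\ell\ge1/n$, then
$$\int_0^t\frac{ds}{\eta_s}\le C\log n. \tag{3.1}$$

**Theorem 3.1.** *Fix $\gamma\in(0,\varepsilon]$ and put $L=n^{\gamma/100}$. Let $\ell=n^{-1+\gamma}$. For $(t,\eta),(t,\eta_1),(t,\eta_2)\in\mathcal D(\ell)$ and deterministic $B$ with $\|B\|_2\le1$,*
$$|m(W_t,\eta)-\mathfrak m_t(\eta)|\prec L^{-6},\qquad\Phi_B(W_t;\eta_1,\eta_2)\prec1. \tag{3.2}$$

The proof occupies the rest of this section. On $\mathcal D(n)$, (3.2) follows from $\|R\|\le1/\eta$. So **assume (3.2) on $\mathcal D(\ell)$** for some $n^{-1+\gamma}\le\ell\le n$. We prove it on $\mathcal D(\ell')$, where $\ell'=\max(\ell/L,n^{-1+\gamma})$. A bounded number of such steps gives the theorem. On $\mathcal D(\ell')$ we have
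$$n\eta\ge L^{100},\qquad n^{-\varepsilon}\le L^{-100}.$$

By (2.2), $m\prec L$ and $\Phi_B\prec L^2\|B\|_2^2$ on $\mathcal D(\ell')$. For $Q=Q(W_t,\eta)$ with $(t,\eta)\in\mathcal D(\ell')$ and $\eta\le n^2$, inequality (2.1) then gives
$$\|Q\mathbf BQ\|_2=\sqrt2\,\|Q\hat BQ\|_2\prec L\|B\|_2,\qquad\operatorname{Tr}Q^2\prec Ln,\qquad\|Q^2\|_2\prec\sqrt{Ln/\eta}. \tag{3.3}$$

On any domain $\mathcal D(\cdot)$ where the first bound of (3.2) holds, we also have
$$|m'-\mathfrak m_t'|\prec L^{-3}/\eta. \tag{3.4}$$
This follows by taking a forward difference with step $L^{-3}\eta$, since on $[\eta,2\eta]$ the second derivative of $m-\mathfrak m_t$ is bounded by $(2m(\eta)+C)/\eta^2$.

### A barrier lemma

Let $(\eta_s)_{0\le s\le t}$ be a characteristic in $\mathcal D(\ell')$ with $\eta_t\le n$. Consider
$$F_s(W)=\operatorname{Re}\operatorname{Tr}(R_1B_1R_2B_2)-b,\qquad R_j=R(W,\zeta_j).$$
Here $\zeta_j,b\in\mathbb R$ and $B_j\in M_{2n}(\mathbb C)$ are deterministic, continuous, piecewise $C^1$ functions of $s$. We require that $|\zeta_j|\ge\eta_s$, and that the $B_j$ and the $s$-derivatives of $B_j,\zeta_j,b$ are $O(n^C)$.

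**Lemma 3.2.** *Fix $c>0$. Suppose that $F_0(A)=0$ and that, uniformly in $s$:*

1. *$\|QB_jQ\|_2\prec L^4$ for $j=1,2$, where $Q=Q(W_s,\eta_s)$;*
2. *w.o.p., if $0\le F_s(W_s)\le1$ then $(\partial_s+\Delta)F_s(W_s)\le n^{-c}/\eta_s$.*

*Then $F_t(W_t)\le1$ w.o.p.*

Here $\partial_s$ is taken with $W$ fixed.

*Proof.* In Steps 1 and 2 we fix $s$ and write $F=F_s$, $\eta=\eta_s$ and $W=W_s$. Define a nonnegative quadratic form in $X$ by
$$\sigma_W(X)^2=\sum_{j,k=1}^2\Big(\|Q\mathbf XR_jB_kQ\|_2^2+\|QB_kR_j\mathbf XQ\|_2^2\Big),$$
where $Q$ and $R_j$ are evaluated at $W$. We use the same definition at other base points.

We first record a deterministic expansion, valid at any base point. Let $E=a\mathbf X+a'\mathbf X'$ with $a,a'\in\mathbb C$ and $\|QEQ\|\le1/2$. Put $\tilde R_j=(\mathbf W+E-\mathrm i\zeta_j)^{-1}$. By the resolvent identity, $\operatorname{Tr}(\tilde R_1B_1\tilde R_2B_2)$ is an affine function of $(a,a')$ plus the remainder
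$$\operatorname{Tr}(B_2R_1E\tilde R_1ER_1B_1R_2)+\operatorname{Tr}(B_1R_2E\tilde R_2ER_2B_2R_1)+\operatorname{Tr}(\tilde R_1ER_1B_1\tilde R_2ER_2B_2).$$
Lemma 2.1(1) and Cauchy–Schwarz show that
$$|\text{remainder}|\le C\big(|a|\,\sigma_W(X)+|a'|\,\sigma_W(X')\big)^2. \tag{3.5}$$
In particular $|\nabla_X^2F|\le C\sigma_W(X)^2$.

**Step 1: second-order terms.** We claim that, at $W$,
$$\mathbb E_U\sigma_W(U)^2\prec\frac{L^9}\eta,\qquad\mathbb E_U|\nabla_UF|^2+|(\mathcal L_Y-\Delta)F|\prec\frac{L^{-40}}\eta. \tag{3.6}$$
For any random direction $X$, Lemma 2.1(1) gives
$$\mathbb E_X\sigma_W(X)^2\le8\,\|\mathbb E_X(Q\mathbf XQ)^2\|\,\max_k\|QB_kQ\|_2^2.$$
Since $Q^2$ is block diagonal, $\mathbb E_U(Q\mathbf UQ)^2=Q\,\mathcal S[Q^2]\,Q$. Its norm is $\prec L/\eta$ by (3.3), which proves the first claim.

For $V$ we have two bounds:
$$\|\mathbb E_V(Q\mathbf VQ)^2\|\le4\eta^{-2}n^{-1/2-\varepsilon},\qquad\|\mathbb E_V(Q\mathbf VQ)^2\|\le\mathbb E_V\|Q\mathbf VQ\|_2^2\prec L^2n^{1/2-\varepsilon}.$$
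Their geometric mean is $2Ln^{-\varepsilon}/\eta$. Hence $|\mathcal L_VF|\prec L^{-91}/\eta$.

Next, omitting indices, Lemma 2.1(1) and (3.3) give
$$\|R\|_2\prec\sqrt{Ln/\eta},\qquad\|RBR\|_2\prec L^4/\eta,\qquad\|RBRBR\|_2\prec L^8/\eta.$$
The derivative $\nabla_UF$ is a sum of two terms $-\operatorname{Re}\operatorname{Tr}(\mathbf U\,RBRBR)$. By (1.2),
$$\mathbb E_U|\nabla_UF|^2\prec L^{16}/(n\eta^2)\le L^{-84}/\eta.$$

The quantity $\frac12\nabla_U^2F$ is a sum of three terms $\operatorname{Re}\operatorname{Tr}(E_1\mathbf UE_2\mathbf U)$, where $(E_1,E_2)$ has the form $(R,RBRBR)$ or $(RBR,RBR)$. Expand $\mathbf U=\hat U+\hat U^*$ and take $\mathbb E_U$. The terms containing one $\hat U$ and one $\hat U^*$ add up to $\Delta F$. Each remaining term is at most $\frac Kn\|E_1\|_2\|E_2\|_2$ in absolute value, by (1.2). Hence $|(\mathcal L_U-\Delta)F|\prec L^{-41}/\eta$, and (3.6) follows.

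**Step 2: third-order terms.** Fix integers $0\le l<k$. Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,(l+\frac12)/k]$ and to $1$ on $[(l+1)/k,\infty)$. Put
$$p_l=\sup_{0\le s\le t}\mathbb P\big(F_s(W_s)\ge l/k\big).$$
We claim that, for every fixed $D$,
$$\sum_i\mathbb E\mathcal R_i(\chi\circ F)\le L^{-70}p_l/\eta+n^{-D}. \tag{3.7}$$

Let $Q_i=Q(W^i,\eta)$ and $\tau=L^{-98}$. Let $\mathcal G_i$ be the event
$$\max_j\|Q_iB_jQ_i\|_2\le L^5,\qquad\|Q_i\mathbf Z_iQ_i\|\le\tau,\qquad\|Q_i\mathbf Z_i'Q_i\|\le\tau.$$
By (3.3) and Lemma 2.3, $\mathcal G_i$ holds w.o.p. conditionally on $(Z_i,Z_i')$. We always have $\mathcal R_i\le n^C\|Z_i'\|_2^2$, and $\sum_i\mathbb E\|Z_i'\|_2^2\le n$. So the complements of the $\mathcal G_i$ contribute less than any fixed power of $1/n$ to (3.7).

Work on $\mathcal G_i$, and put $\sigma_i=\sigma_{W^i}(Z_i)+\sigma_{W^i}(Z_i')$. Then $\sigma_i\le C\tau L^5\le1$. Apply the expansion at the base point $W^i$, with $E=a\mathbf Z_i+a'\mathbf Z_i'$. On the polydisc $|a|,|a'|\le1/(4\tau)$, the trace is holomorphic and bounded by $4L^{10}$. By (3.5), its remainder is bounded there by $C\sigma_i^2/\tau^2$.

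Cauchy's estimates now give, at all points of $W^i+\mathcal P_i$ and for all directions in $\mathcal P_i$,
$$|\nabla F|\le CL^{-88},\qquad|\nabla^2F|\le C\sigma_i^2,\qquad|\nabla^3F|\le C\tau\sigma_i^2.$$
In particular $\nabla_{Z_i'}F(W^i+P)=\nabla_{Z_i'}F(W)+O(\sigma_i^2)$ for $P\in\mathcal P_i$. The chain rule yields
$$\mathcal R_i(\chi\circ F)\le CL^{-88}\big(\sigma_i^2+|\nabla_{Z_i'}F(W)|^2\big).$$
Also, $F$ varies by $o(1)$ on $W^i+\mathcal P_i$. Therefore $\mathcal R_i(\chi\circ F)$ vanishes unless both $F(W)\ge l/k$ and $F(W')\ge l/k$.

It remains to move $\sigma_i$ to the base points $W$ and $W'$. Use the identities
$$R_j(W^i)-R_j(W)=\sqrt s\,R_j(W)\mathbf Z_iR_j(W^i)=\sqrt s\,R_j(W^i)\mathbf Z_iR_j(W),$$
the first for the first type of term in $\sigma$, and the second for the second type. With both parts of Lemma 2.1, they give
$$\sigma_{W^i}(Z_i')\le C(\log n)\,\sigma_W(Z_i')+2\tau\,\sigma_{W^i}(Z_i).$$
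Adding the symmetric inequality and absorbing the last terms, we obtain
$$\sigma_i\le C(\log n)\big(\sigma_W(Z_i')+\sigma_{W'}(Z_i)\big).$$

Recall that $(W',Z_i)$ has the law of $(W,Z_i')$. Also $\sum_i\mathbb E\,q(Z_i')\le\mathbb E\,q(U)$ for every nonnegative quadratic form $q$. Hence
$$\sum_i\mathbb E\big[1_{\mathcal G_i}\mathcal R_i(\chi\circ F)\big]\le L^{-87}\,\mathbb E\Big[1_{\{F(W)\ge l/k\}}\,\mathbb E_U\big(\sigma_W(U)^2+|\nabla_UF(W)|^2\big)\Big].$$
Together with (3.6), this proves (3.7).

**Step 3: iteration.** We have
$$\mathcal L_Y(\chi\circ F)=\chi'(F)\mathcal L_YF+\tfrac12\chi''(F)\,\mathbb E_Y|\nabla_YF|^2 .$$
Here $\chi'\ge0$, and both derivatives of $\chi$ are supported in $[l/k,1]$. Combining Lemma 2.2, assumption 2, (3.6) and (3.7), we get
$$\frac d{ds}\mathbb E\chi(F_s(W_s))\le C_k\big(n^{-c}+L^{-39}\big)\frac{p_l}{\eta_s}+O(n^{-D}).$$
Since $\chi(F_0(A))=0$, integration and (3.1) give
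$$p_{l+1}\le n^{-c'}p_l+O(n^{-D}),$$
where $c'>0$ does not depend on $k$. Thus $p_k\le n^{-kc'}+O(n^{-D})$. As $k$ and $D$ are arbitrary, the lemma follows. ∎

### Completion of the induction

We apply Lemma 3.2 three times. Throughout, $\|B\|_2\le1$.

**(a) The bound on $m$.** Take a characteristic $\eta_s=\eta_s(\omega)$ ending in $\mathcal D(\ell')$. We may assume $\eta_t<\ell$. Write $m_0=m_0(\omega)$ and
$$\beta_s=2\kappa^{-2}+\frac{1}{L\eta_s}+\frac{m_0}{\eta_s}1_{\{\eta_s<\ell\}},\qquad y_s=L^{-7}\exp\int_0^s\beta_u\,du.$$
Since $m_0/\eta_s=-\frac d{ds}\log\eta_s$, we have $\int_0^t\beta_s\,ds\le C+\log L$. So $L^{-7}\le y_s\le CL^{-6}$.

Set
$$F_s(W)=\pm\frac{m(W,\eta_s)-m_0}{y_s}.$$
This has the required form, because $m=\frac\eta{2n}\operatorname{Tr}\big(R(\eta)R(-\eta)\big)$. We may take $B_2=\pm B_1=(\eta_s/(2ny_s))^{1/2}I$, and then assumption 1 follows from (3.3). By (2.3),
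$$(\partial_s+\Delta)F_s=(m'-\beta_s)F_s.$$
If $\eta_s\ge\ell$, then $m'\le\beta_s$ w.o.p. by (3.4). If $\eta_s<\ell$ and $0\le F_s\le1$, then $m'\le m/\eta_s\le(m_0+y_s)/\eta_s\le\beta_s$. So assumption 2 holds.

Using both signs, we get $|m(W_t,\eta_t)-m_0|\le CL^{-6}$ w.o.p. Thus the first bound of (3.2), and with it (3.4), holds on $\mathcal D(\ell')$.

**(b) A bound on $\psi_B'$.** We show that
$$|\psi_B'(W_t,\eta)|\prec\sqrt{n/\eta}\qquad\text{on }\mathcal D(\ell'). \tag{3.8}$$
Since $\psi_B'=\mathrm i\operatorname{Tr}(R\hat BR)$, we always have $|\psi_B'|\le\sqrt{2n}\,\eta^{-2}$. This settles the case $\eta\ge1$.

Otherwise take the characteristic ending at $(t,\eta)$ and put $\Psi_s(W)=J_s\,\psi_B'(W,\eta_s)$. By (2.3) and $\mathfrak m_s'=m_0'/J_s$,
$$(\partial_s+\Delta)\Psi_s=J_s\big[(m'-\mathfrak m_s')\psi_B'+(m-\mathfrak m_s)\psi_B''\big].$$
By (3.3),
$$|\psi_B'|+\eta_s|\psi_B''|\le C\|Q\hat BQ\|_2\|Q^2\|_2\prec L^{3/2}\sqrt{n/\eta_s}.$$
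Part (a) therefore gives $|(\partial_s+\Delta)\Psi_s|\prec L^{-3/2}\sqrt{n/\eta_t}\,/\eta_s$.

For $u\in\{\pm1,\pm\mathrm i\}$, apply Lemma 3.2 to
$$F_s=\sqrt{\eta_t/n}\,\operatorname{Re}\big[u\,(\Psi_s-\Psi_0(A))\big].$$
Here $B_1=\mathrm iuJ_s\hat B$ and $B_2=\sqrt{\eta_t/n}\,I$, which satisfy assumption 1 by (3.3). Since $|\Psi_0(A)|\le\sqrt{2n}\,\kappa^{-2}$ and $J_t\ge\kappa^2/2$, we obtain (3.8).

**(c) The bound on $\Phi_B$.** If both spectral parameters are at least $1$, then $\Phi_B\le1$. Otherwise let $\zeta_1(s),\zeta_2(s)$ be the characteristics ending at the two given points, and let $\eta_s$ be the lower one. Put $\Phi_s(W)=\Phi_B(W;\zeta_1(s),\zeta_2(s))$. By (2.4),
$$(\partial_s+\Delta)\Phi_s=\sum_{j=1}^2(m-\mathfrak m_s)(\zeta_j)\,\partial_{\zeta_j}\Phi_B+\frac2n\zeta_1\zeta_2|\Theta|^2.$$
The spectral theorem gives $|\partial_{\zeta_j}\Phi_B|\le\Phi_B/\zeta_j$, so the sum is $\prec L^{-6}L^2/\eta_s$. By (2.5) and (3.8), the last term is $\prec1/\eta_s$.

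For any fixed $\delta>0$, Lemma 3.2 therefore applies to $F_s=n^{-\delta}(\Phi_s-\Phi_0(A))$, with $c=\delta/2$. Assumption 1 again follows from (3.3). Since $\Phi_0(A)\le\kappa^{-2}$, we get $\Phi_t(W_t)\le\kappa^{-2}+n^\delta$ w.o.p.

This is the second bound of (3.2) on $\mathcal D(\ell')$. Theorem 3.1 is proved. ∎

## 4. The least singular value

**Theorem 4.1.** *Under (H1)–(H3), uniformly in $x\ge0$,*
$$\mathbb P\big(s_{\min}(A+Y)\le x/n\big)\le n^{o(1)}\big(x+n^{-\varepsilon/2}\big).$$

*Proof.* It suffices to treat $n^{-\varepsilon/2}\le x\le1/4$. Let $W=A+Y$ and $\eta_0=x/n$.

Since $\gamma$ in Theorem 3.1 is arbitrarily small, (2.2) gives $m\prec1$ and $\Phi_B\prec\|B\|_2^2$ for all spectral parameters at least $1/n$. By (2.1),
$$\operatorname{Tr}Q(W,1/n)^2\prec n. \tag{4.1}$$
For $\eta\in[\eta_0,1/n]$ put $\Lambda=(n\eta)^{-1}\le n^{\varepsilon/2}$. By (2.1) and (2.2), the weight $Q=Q(W,\eta)$ satisfies
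$$\|Q\mathbf BQ\|_2\prec\Lambda\|B\|_2. \tag{4.2}$$

**Step 1: an upper bound for the generator.** Let $f_\eta(W)=\log\det(WW^*+\eta^2)$. Then
$$\nabla_Xf_\eta=\operatorname{Re}\operatorname{Tr}(R\mathbf X),\qquad\nabla_X^2f_\eta=-\operatorname{Re}\operatorname{Tr}(R\mathbf XR\mathbf X),\qquad\nabla_X\nabla_Z^2f_\eta=2\operatorname{Re}\operatorname{Tr}(R\mathbf XR\mathbf ZR\mathbf Z).$$
Apply Lemma 2.2 at $t=1$. The time derivative is $\frac12\mathbb E\operatorname{Re}\operatorname{Tr}R(\mathbf W-\mathbf A)$. By (4.2) with $B=A$,
$$|\operatorname{Tr}R(\mathbf W-\mathbf A)|\le2n+\sqrt{2n}\,\|Q\mathbf AQ\|_2\prec\Lambda n=1/\eta.$$
By (4.2) and Lemmas 2.1 and 2.3, conditionally on $(Z_i,Z_i')$ we have $\mathcal R_i(f_\eta)\prec\Lambda^3n^{-\varepsilon}\|Z_i'\|_2^2$. Hence
$$\sum_i\mathbb E\mathcal R_i(f_\eta)\le n^{o(1)}\Lambda^3n^{1-\varepsilon}\le n^{o(1)}/\eta.$$
Finally, $|\mathcal L_Vf_\eta|\le\mathbb E_V\|Q\mathbf VQ\|_2^2\prec\Lambda^2n^{1/2-\varepsilon}\le1/\eta$.

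These three estimates give $\mathbb E\mathcal L_Uf_\eta(W)\le n^{o(1)}/\eta$. Integrating,
$$\mathbb E\int_{\eta_0}^{1/n}2\mathcal L_Uf_\eta(W)\,d\eta\le n^{o(1)}. \tag{4.3}$$

**Step 2: a deterministic lower bound.** The eigenvalues $\lambda_a$ of $\mathbf W$ are the numbers $\pm s_j(W)$. Its eigenvectors are $e_a=(u_j,\pm v_j)/\sqrt2$, where $u_j,v_j$ are the singular vectors of $W$. Put $w_{ab}=\mathbb E_U|e_a^*\mathbf Ue_b|^2$.

For unit vectors $u,v$ we have $\mathbb E|u^*Uv|^2=1/n$, so $0\le w_{ab}\le1/n$. The four weights belonging to the pair $\pm s_j$ sum to $2\,\mathbb E_U|u_j^*Uv_j|^2=2/n$.

The formula for $\nabla_X^2f_\eta$ gives
$$\int_{\eta_0}^{1/n}2\mathcal L_Uf_\eta\,d\eta=\sum_{a,b}w_{ab}\,g[\lambda_a,\lambda_b],$$
where $g[\cdot,\cdot]$ is the divided difference (the derivative, on the diagonal) of
$$g(\lambda)=\int_{\eta_0}^{1/n}\frac{\lambda\,d\eta}{\lambda^2+\eta^2}=\arctan(\lambda/\eta_0)-\arctan(n\lambda).$$
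We use three elementary bounds.

* If $|\lambda|,|\lambda'|\le\eta_0$, then $g[\lambda,\lambda']\ge\frac1{2\eta_0}-n\ge\frac1{4\eta_0}$.
* If $\lambda\lambda'\le0$, then $g[\lambda,\lambda']\ge0$, because $g$ has the sign of its argument.
* If $\lambda\lambda'>0$, then integrating $g'(y)\ge-2n(1+n|y|)^{-2}$ gives $g[\lambda,\lambda']\ge-\dfrac{2n}{(1+n|\lambda|)(1+n|\lambda'|)}$.

Therefore
$$\sum_{a,b}w_{ab}\,g[\lambda_a,\lambda_b]\ge\frac1{2x}1_{\{s_{\min}(W)\le\eta_0\}}-2\Big(\sum_a\frac1{1+n|\lambda_a|}\Big)^2.$$
The last sum is at most $n^{-1}\operatorname{Tr}Q(W,1/n)^2$, which is $\prec1$ by (4.1). Taking expectations and using (4.3), we get $\mathbb P(s_{\min}(W)\le x/n)\le n^{o(1)}x$. ∎

## 5. The circular law

**Lemma 5.1.** *Under (H1)–(H3), in probability,*
$$\frac1n\log|\det(A+Y)|-\frac12\Big(\operatorname{tr}\log(AA^*+\omega_*^2)-\omega_*^2\Big)\to0.$$

*Proof.* Let $W=A+Y$ and $\mathfrak m=\mathfrak m_1$. For $\eta\ge0$ put
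$$u(\eta)=\tfrac12\operatorname{tr}\log(WW^*+\eta^2),\qquad\mathfrak u(\eta)=\tfrac12\operatorname{tr}\log\big(AA^*+(\eta+\mathfrak m(\eta))^2\big)-\tfrac12\mathfrak m(\eta)^2.$$
Since $\mathfrak m(0)=\omega_*$, we must show that $u(0)-\mathfrak u(0)\to0$. We have $u'=m$. The relation $\mathfrak m=m_0(\eta+\mathfrak m)$ gives $\mathfrak u'=\mathfrak m$.

Fix $H\ge1$ and let $\ell=n^{-1+\varepsilon}$. Since $\mathbb E\operatorname{tr}WW^*\le K+1$ and $\mathfrak m(H)\le1/H$, comparison with $\log H$ gives $\mathbb E|u(H)-\mathfrak u(H)|\le C/H^2$. By Theorem 3.1, $\mathbb E\int_\ell^H|m-\mathfrak m|\,d\eta\to0$. Also $\int_0^\ell\mathfrak m\,d\eta\le\ell$.

By Theorems 3.1 and 4.1, with probability tending to one we have $m(\ell)\le2$ and $s_{\min}(W)\ge n^{-2}$. On this event $m(\eta)\le\min(n^4\eta,\,2\ell/\eta)$ for $\eta\le\ell$. Splitting the integral at $n^{-3}$ gives
$$\int_0^\ell m\,d\eta\le n^{-2}+6\ell\log n.$$
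Let $n\to\infty$ and then $H\to\infty$. ∎

**Proposition 5.2.** *Along any sequence with $n\to\infty$, let $Y$ satisfy (H1) and (H2), and let $A_0$ be deterministic with $\operatorname{tr}A_0A_0^*\to0$. Then $\mathbb E\,d_{BL}(\mu_{A_0+Y},\mu_\circ)\to0$.*

*Proof.* We use Girko's Hermitization; see [BC]. Let $X=A_0+Y$. Fix $|z|<1$ and put $A=A_0-z$.

By the Hoffman–Wielandt inequality, $\frac1n\sum_j(s_j(A)-|z|)^2\to0$. So (H3) holds for large $n$ with $\kappa^2=(1-|z|^2)/2$. Moreover $\omega_*^2\to1-|z|^2$ and $\operatorname{tr}\log(AA^*+\omega_*^2)\to0$. Lemma 5.1 gives
$$u_n(z):=\frac1n\log|\det(X-z)|\to\frac{|z|^2-1}2\quad\text{in probability}.$$

We have $\int_{|z|<1}\log^2|\lambda-z|\,d^2z\le C(1+|\lambda|^2)$ for every $\lambda\in\mathbb C$. By Jensen's inequality and Schur's inequality $\sum_j|\lambda_j(X)|^2\le\|X\|_2^2$, the quantity $\mathbb E\int_{|z|<1}u_n^2\,d^2z$ is bounded. The convergence therefore holds in $L^1(\mathbb P\otimes d^2z)$ on the disc.

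The Laplacian of $u_n$ in $z$ is $2\pi\mu_X$. Hence $\mu_X(\varphi)\to\mu_\circ(\varphi)$ in probability for every smooth $\varphi$ compactly supported in the open disc. Since $\mu_\circ$ gives the open disc mass one, $\mu_X\to\mu_\circ$ weakly in probability. ∎

The proposition holds along every admissible sequence, so the convergence is uniform over $Y$ and over all $A_0$ with $\operatorname{tr}A_0A_0^*\le\delta_n$, for any given $\delta_n\to0$.

**Proof of Theorem 1.3.** Take $V=0$. Apply Proposition 5.2 with $A_0=0$, and Theorem 4.1 with $A=-zI$. ∎

**Proof of Theorem 1.4.** The first condition in (1.3) gives $\sum_i\mathbf T_i^2=I$ and $\sum_i|\operatorname{Tr}(T_iB^*)|^2=\|B\|_2^2/n$ for all $B$. Taking $B=T_j$ shows that $\|T_j\|_2^2\le1/n$.

Let $X=\sum_i\xi_iT_i$ and
$$\mathcal J=\{i:|\xi_i|>n^{1/3}\},\qquad p=\mathbb P(|\xi|>n^{1/3})\le n^{-2/3}.$$
Let $a_n$ and $v_n^2$ be the mean and variance of $\xi$ conditioned on $|\xi|\le n^{1/3}$. Then $a_n\to0$ and $v_n\to1$.

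Condition on the $\sigma$-field $\mathcal F$ generated by $\mathcal J$ and $(\xi_i)_{i\in\mathcal J}$. The variables $\xi_i^\circ=(\xi_i-a_n)/v_n$ for $i\notin\mathcal J$ are then i.i.d., centered and of variance one. For $i\in\mathcal J$, let $\xi_i^\circ$ be fresh independent variables with the same law. Set
$$Y=\sum_{i\notin\mathcal J}\xi_i^\circ T_i,\qquad V=\sum_{i\in\mathcal J}\xi_i^\circ T_i,\qquad A_0=v_n^{-1}\,\mathbb E[X\mid\mathcal F].$$
Then $X=v_n(A_0+Y)$. We check the hypotheses of Proposition 5.2, conditionally on $\mathcal F$, with $\varepsilon=1/7$.

For (H1), we have $\|\xi_i^\circ T_i\|_2\le3n^{-1/6}\le n^{-1/7}$.

For (H2), the matrix $Y+V$ is conditionally $K$-isotropic by (1.3), and $\mathbb E[\mathbf V^2\mid\mathcal F]=\sum_{i\in\mathcal J}\mathbf T_i^2$. The matrix Chernoff inequality [Tr, Theorem 5.1.1] states that independent matrices $0\le P_i\le b\,I$ of size $2n$ satisfy
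$$\mathbb E\Big\|\sum_iP_i\Big\|\le(e-1)\Big\|\sum_i\mathbb EP_i\Big\|+b\log(2n).$$
It gives $\mathbb E\|\sum_{i\in\mathcal J}\mathbf T_i^2\|\le2p+n^{-1}\log(2n)=O(n^{-2/3})$. Since $2/3>1/2+1/7$, (H2) holds with probability tending to one.

Finally, orthogonality gives
$$\mathbb E\,\big\|\mathbb E[X\mid\mathcal F]\big\|_2^2=n-v_n^2(1-p)n=o(n).$$
So $\operatorname{tr}A_0A_0^*\to0$ in probability. Apply Proposition 5.2 conditionally on $\mathcal F$, and use $v_n\to1$. ∎

## 6. Finite groups

Let $\pi(\rho)=d_\rho^2/|G|$ be the Plancherel measure. Decomposing the regular representation gives
$$\mu_{M_G}=\sum_\rho\pi(\rho)\,\mu_{Y_\rho}.$$
For $\rho$ of real or quaternionic type, choose an orthonormal basis in which $\rho=\Omega\overline\rho\,\Omega^{\mathsf T}$. The Schur orthogonality relations [Se] then read, for every type,
$$\frac1{|G|}\sum_g\rho(g)_{ab}\overline{\rho(g)_{ce}}=\frac{\delta_{ac}\delta_{be}}{d_\rho},\qquad\frac1{|G|}\sum_g\rho(g)_{ab}\rho(g)_{ce}=\frac{\Omega_{ac}\Omega_{be}}{d_\rho}.$$
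For $T_g=|G|^{-1/2}\rho(g)$, the second relation says that $\sum_gT_gXT_g=\Omega X^{\mathsf T}\Omega/d_\rho$. So (1.3) holds with $n=d_\rho$ and $K=1$, and $Y_\rho$ has the covariance (1.1).

Let $\tilde\xi$ be the centered Gaussian variable with the same real covariance as $\xi$. The corresponding block $\tilde Y_\rho$ has the law of $\Gamma$. Applying Theorem 1.4 to both $\xi$ and $\tilde\xi$ gives
$$\lim_{d_0\to\infty}\ \sup_{G,\ \rho:\ d_\rho>d_0}\Big(\mathbb E\,d_{BL}(\mu_{Y_\rho},\mu_\circ)+d_{BL}(\theta_\rho,\mu_\circ)\Big)=0. \tag{6.1}$$

**Proof of Theorem 1.1.** Fix a real bounded Lipschitz function $\varphi$ and put $x_\rho=\mu_{Y_\rho}(\varphi)-\theta_\rho(\varphi)$. By (6.1), $\sum_{d_\rho>d_0}\pi(\rho)\,\mathbb E|x_\rho|$ is uniformly small when $d_0$ is large.

For the remaining representations we follow the second moment argument of [Me]. Let $d_\rho,d_{\rho'}\le d_0$, with $\rho'$ equivalent to neither $\rho$ nor $\overline\rho$. By Schur orthogonality, $Y_\rho$ and $Y_{\rho'}$ are uncorrelated as real random vectors.

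The pair $(Y_\rho,Y_{\rho'})$ is a sum of independent vectors of bounded dimension, with norms at most $\sqrt{2d_0/|G|}\,|\xi_g|$. Its covariance takes only finitely many values. By the Lindeberg central limit theorem, along any sequence with fixed dimensions and types it converges in law to a pair of independent Gaussian matrices (1.1).

The map $X\mapsto\mu_X(\varphi)$ is bounded and continuous. Hence $\mathbb Ex_\rho x_{\rho'}\to0$ uniformly over such pairs. The excluded pairs have $\pi\otimes\pi$-measure at most $2d_0^2/|G|$. Therefore
$$\mathbb E\Big(\sum_{d_\rho\le d_0}\pi(\rho)x_\rho\Big)^2\to0.$$
Letting $d_0\to\infty$ gives $\mathbb E|\sum_\rho\pi(\rho)x_\rho|\to0$.

By Schur's inequality, both $\mathbb E\mu_{M_G}$ and $\sum_\rho\pi(\rho)\theta_\rho$ have second moment at most one. We can thus restrict to a large disc and use a finite net of test functions there. This proves the convergence in $d_{BL}$.

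For the last assertion, recall that $\operatorname{cp}(G)$ is the number of conjugacy classes divided by $|G|$. Therefore
$$\operatorname{cp}(G)=\sum_\rho\pi(\rho)\,d_\rho^{-2}.$$
If $\operatorname{cp}(G)\to0$, then $\pi(d_\rho\le d_0)\to0$ for every $d_0$, and (6.1) gives the circular law.

Otherwise $\pi(d_\rho\le d_0)\ge c$ along a subsequence, for some $d_0$ and $c>0$. The support of $\tilde Y_\rho$ contains arbitrarily large scalar matrices, as one sees by varying only the coefficient of the identity element. So each of the finitely many measures $\theta_\rho$ with $d_\rho\le d_0$ gives positive mass to $\{|z|>2\}$, and the circular law fails. ∎

**Proof of Theorem 1.2.** If $\rho$ is nontrivial, then $\sum_g\rho(g)=0$. The corresponding block of the normalized adjacency matrix is therefore $\sum_gZ_g$, where
$$Z_g=\frac{1_\Sigma(g)-q}{\sqrt{q(1-q)|G|}}\,\rho(g).$$
This sum is $1$-isotropic by Schur orthogonality. Since $d_\rho^2\le|G|$,
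$$\|Z_g\|_2^2\le\frac{d_\rho}{q|G|}\le d_\rho^{-2\varepsilon}.$$
Theorem 1.3 applies uniformly as $d_\rho\to\infty$. Since $\operatorname{cp}(G)\to0$, the representations of bounded dimension have vanishing Plancherel measure. ∎
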